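\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bb}{\mathbf b}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcounter{rem}[section]
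\newenvironment{remark}{\par\medskip\noindent\stepcounter{rem}{\tt Remark \thesection.\arabic{rem}:}}{\par\medskip}
\newenvironment{proof}{\par\noindent{\tt Proof:}}{\ $\Box$\par\medskip}

\begin{document}

\title{Sharp exponents and transversality\\ for the splitting at a simple resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At a simple resonance of an analytic Hamiltonian $H_0(p)+\eps f(p,q)$ with $n+1\geq3$ degrees of freedom, the whiskers of a Diophantine $n$-torus are exponentially close to each other. We prove matching lower bounds for almost every perturbation $f$, in the sense of prevalence. For \emph{every} sufficiently small $\eps$ there are at least $2^{n+1}$ transverse homoclinic orbits. The exponents of the splitting distance, and of all $n$ eigenvalues of the splitting matrix at four or more of these orbits, are given by the successive minima of an explicit norm on $\Z^n$. They are determined up to a factor $1+o(1)$ on analyticity domains adapted to the resonance, and up to a bounded factor on general domains. The frequency is an arbitrary Diophantine vector, and there is no second small parameter.
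\end{abstract}

\tableofcontents

\section{Introduction}

Arnold's mechanism of instability \cite{A} rests on transverse intersections of the whiskers of invariant tori. In a real-analytic system
\begin{equation}\label{ham}
H=H_0(p)+\eps f(p,q),\qquad (p,q)\in\R^{n+1}\times\T^{n+1},\quad n\geq2,
\end{equation}
whiskered $n$-tori are born at simple resonances \cite{Tr}. Their stable and unstable whiskers are exponentially close in $\eps$, and it is hard even to show that they differ.

The results known for the general system (\ref{ham}) are existence statements and upper bounds. Eliasson \cite{El} obtained homoclinic orbits as critical points of a function on $\T^n$. Sauzin \cite{Sa} and Lochak, Marco and Sauzin \cite{LMS} estimated the splitting by means of the Hamilton--Jacobi equation. Rudnev \cite[Theorem 1]{R} applied this method to a general simple resonance. He obtained $2n+2$ homoclinic orbits and an exponentially small upper bound, with constants determined by the analyticity domain. Lower bounds and transversality were left aside there.

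For $n\geq2$ fast frequencies, the lower bounds known to us concern a pendulum coupled to rotators, with an additional small parameter and prescribed Fourier coefficients. Early results are in \cite{DGJS,Sa,LMS}. The most complete ones are due to Delshams, Gonchenko and Guti\'errez. They bound the splitting distance from below for two frequencies of constant type \cite{DGG1}, and find its size for three frequencies from a complex cubic field \cite{DGG3}. For quadratic frequency ratios they prove transversality outside a sequence of intervals of $\eps$ \cite{DGG2}. In \cite{DGG2,DGG3} the coupling carries an extra factor $\eps^r$, $r>3$, which makes the Melnikov approximation valid. Transversality for all small $\eps$ is known for the golden and silver ratios, under conditions on the phases; see \cite{DG} and the account in \cite{DGG2}. Couplings of order one have been treated when only one frequency is fast \cite{BFGS,Gu}.

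This paper proves lower bounds and transversality for (\ref{ham}) itself, for all $n\geq2$, all Diophantine frequencies $\omega$, almost all $f$, and all small $\eps$. Let $E_1\leq\dots\leq E_n$ be the successive minima on $\Z^n$ of the norm
\[
N(k)=\rho\,|k\cdot\omega|/\sqrt\eps+\sigma|k|,
\]
where $\rho$ and $\sigma$ are the widths of analyticity in the separatrix time and in the fast angles. On a domain adapted to the resonance, the splitting distance is $e^{-(1+o(1))E_1}$. At two or more orbits on each branch of the separatrix, the $j$th eigenvalue of the splitting matrix has modulus $e^{-(1+o(1))E_j}$. The $2n+2$ homoclinic orbits are replaced by $2^{n+1}$ transverse ones. Unlike the work on models, we find only the exponents and not the prefactors.

The proof does not approximate the splitting by a Melnikov function. It shows that the dominant Fourier coefficients of the splitting potential can be moved independently by varying high harmonics of $f$, and deduces that degenerate situations are improbable. Several ingredients are borrowed. The splitting potential and the straightening of its characteristic vector field come from \cite{El,Sa,LMS,R}. For $n=2$ the two minima correspond to the essential dominant harmonics of \cite{DGG2}. That global minima stay non-degenerate throughout a generic one-parameter family is used by Cheng and Zhou \cite{CZ}; we need a quantitative version with $n$ different exponential scales. It relies on analogues of the estimates of Wegner \cite{We} and Minami \cite{Mi}. Measures on analytic potentials with independent Fourier coefficients appear in \cite{BC}.

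Section 2 derives the normal form and ends with the main result, Theorem \ref{main}. Section 3 constructs the splitting potential as a holomorphic function of the perturbation. Section 4 proves the lower bounds and concludes the proof. Appendix A constructs the peak functions used there. Appendix B shows that one term in the exponent of the bound stated in \cite{R} cannot be kept in general.

\section{Normal form and the separatrix}

\subsection{Preliminaries}

Write $p=(y,I)\in\R\times\R^n$ and $q=(x,\ph)\in\T\times\T^n$, where $\T=\R/2\pi\Z$. After a unimodular change of the angles and a translation, the resonant angle is $x$ and the resonant action is $p=0$.

\medskip\noindent{\bf Notation:}
\begin{enumerate}
\item $\nu=\eps^{-1/2}$ is always large, and $|k|=\sum|k_j|$. A subscript $k\in\Z^n$ denotes a Fourier coefficient in $\ph$, and $\langle\cdot\rangle$ the mean in $\ph$. Bounds on $|\Im\ph|$ are componentwise. We put
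\[
a_k=\nu\,k\cdot\omega,\qquad L=\partial_s+\nu\omega\cdot\partial_\ph .
\]
\item Positive constants $C,c$ do not depend on $\nu$. Exponents $b$ depend only on $n$ and on $\tau$ below. All three may change from line to line. We write $X\lesssim Y$ for $X\leq C\nu^bY$, so that \emph{this sign ignores powers of $\nu$}.
\item A holomorphic function is called real if it is real at real points. The supremum norm is $|\cdot|$.
\end{enumerate}

\noindent{\bf Model statement:}
{\em\begin{enumerate}
\item $H_0$ is real-analytic near $0$, with $H_0(0)=0$ and $DH_0(0)=(0,\omega)$. Here $|k\cdot\omega|\geq\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\in\Z^n\setminus\{0\}$.
\item $D^2H_0(0)p\cdot p=(y+\theta\cdot I)^2+\Theta I\cdot I$, where $\theta\in\R^n$ and $\det\Theta\neq0$.
\item $f$ is real, holomorphic and bounded on the product of a complex ball about $p=0$ and a tube $\cT=\{q:\Im q\in\mathcal B\}$. The set $\mathcal B=-\mathcal B$ is non-empty, open, convex and bounded.
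\item $U(x)=\langle f(0,x,\cdot)\rangle$ attains its maximum over $\T$ only at $x=0$, with $U(0)=0$ and $U''(0)=-\lambda^2$, $\lambda>0$.
\end{enumerate}}
\noindent Any positive definite Hessian takes the form in item 2 after a scaling of the actions. Item 4 is the general position assumption of \cite{R}.

Fix $\sigma_0,\sigma>0$ such that $\cT$ contains
\[
\cT(\sigma_0,\sigma)=\{q:\ |\Im x|<\sigma_0,\ |\Im(\ph-\theta x)|<\sigma\}.
\]
We call $\cT$ \emph{adapted} if $\cT=\cT(\sigma_0,\sigma)$. When $\theta=0$, the usual strip $|\Im q|<\sigma$ is adapted.

Genericity is expressed by means of the random potential
\begin{equation}\label{gauss}
G(q)=\sum_{m\in\Z,\ k\neq0}\mathsf g_{m,k}\,w_{m,k}\,e^{i(mx+k\cdot\ph)},\qquad
w_{m,k}=\frac{c_*(|m|+|k|)^{-n-2}}{\sup_{\cT}|e^{i(mx+k\cdot\ph)}|}.
\end{equation}
Here $c_*>0$ is arbitrary, and the $\mathsf g_{m,k}$ are standard complex Gaussian variables, independent except that $\mathsf g_{-m,-k}=\overline{\mathsf g_{m,k}}$. Almost surely the series converges uniformly on $\cT$. Adding it to $f$ does not change $U$. A property which holds for $f+G$, for every $f$ and almost every $G$, is prevalent in the sense of \cite{HSY}. In particular it is dense.

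\subsection{Averaging near the resonance}

Replace $p$ by $p/\nu$, divide $H$ by $\eps$, and take $y+\theta\cdot I$ and $\ph-\theta x$ as the new $y$ and $\ph$. We call these canonical variables \emph{scaled}. In them $x$ ranges over a strip, and \emph{periodic} will mean invariant under $\ph\mapsto\ph+2\pi\Z^n$ and under $(x,\ph)\mapsto(x+2\pi,\ph-2\pi\theta)$. The Hamiltonian becomes $Z_0+(f|_{p=0}-U)+O(1/\nu)$, where
\[
Z_0=\nu\omega\cdot I+\tfrac12y^2+\tfrac12\Theta I\cdot I+U(x).
\]
Let $\bar y=\sup_{|\Im x|<\sigma_0}|2U(x)|^{1/2}$ and
\[
\cD(h,\sigma')=\{|p|<\bar y+2,\ |\Im x|<h,\ |\Im\ph|<\sigma'\}.
\]
Write $f=f^\lo+f^\hi$, where $f^\lo$ consists of the harmonics with $|k|\leq(\log\nu)^2$.

\begin{lemma}[Normal form]\label{nf}
Fix $B,\delta>0$ and an integer $M\geq1$, and let $|f|\leq B$. On $\cD(\sigma_0-\delta,\sigma-\delta)$ there are a real canonical map $\Psi$, preserving periodicity, and real periodic functions $Z,P_0$ with the following properties. They depend on $f$ only through $f^\lo$, the function $Z$ is independent of $\ph$, and $|\Psi-\id|+|Z-Z_0|\leq C/\nu$. For $0\leq t\leq\nu^{-M}$, the map $\Psi$ transforms $H_0+\eps(1+t)f$, written in the scaled variables, into $Z+P$, where
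\begin{equation}\label{P}
P=P_0+(tf+f^\hi)\circ\Psi,\qquad |P|\leq C\nu^{-M}.
\end{equation}
\end{lemma}

\begin{proof}
Write the scaled form of $H_0+\eps f^\lo$ as $\nu\omega\cdot I+Y+R$, with $Y$ independent of $\ph$ and $\langle R\rangle=0$. Both are $O(1)$ on a domain slightly larger than the stated one. On a slightly smaller domain, the equation $\nu\omega\cdot\partial_\ph\chi=R$ has a periodic solution with $|\chi|\leq C|R|/\nu$. The time-one map of $\chi$ turns the Hamiltonian into $\nu\omega\cdot I+Y+O(|R|/\nu)$. Add the mean of the error to $Y$ and repeat. After $M$ steps one has $\Psi$, $Z$ and $P_0=O(\nu^{-M})$. Finally, $|f^\hi\circ\Psi|\leq Ce^{-c(\log\nu)^2}$.
\end{proof}

\subsection{The separatrix in complex time}\label{sep}

Let $x_0(s)$ be the solution of $x''=-U'(x)$ which increases from $0$ to $2\pi$, with $x_0(0)=\pi$. Put
\begin{equation}\label{rho}
\rho=\sup\{r:\ x_0\text{ is holomorphic and }|\Im x_0|<\sigma_0\text{ on }|\Im s|<r\}.
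\end{equation}
Near $\Re s=\mp\infty$ the function $x_0$ is holomorphic in $e^{\pm\lambda s}$. So $\rho>0$, and for $r<\rho$ the maximum $h(r)=\max_{|\Im s|\leq r}|\Im x_0(s)|$ is attained. The maximum principle on each half of the strip gives
\begin{equation}\label{mp}
|\Im x_0(s)|\leq h(r)\,|\Im s|/r\quad(|\Im s|\leq r),\qquad\text{hence}\qquad h(r)/r\geq x_0'(0)>0 .
\end{equation}
Thus $\rho<\infty$. Moreover $h(r)\to\sigma_0$ as $r\to\rho$. Otherwise $(x_0\bmod2\pi,\,x_0')$ would stay in a compact part of the domain of the differential equation, and $x_0$ would continue to a wider strip with $|\Im x_0|<\sigma_0$. For $U=\cos x-1$ one finds $\rho=\arcsin\tanh(\sigma_0/2)$.

From now on fix $r\in(\rho/2,\rho)$ and $\sigma'\in(\sigma/2,\sigma)$. In Lemma \ref{nf} take $\delta$ with $h(r)<\sigma_0-2\delta$ and $\sigma'<\sigma-2\delta$.

The flow of $Z$ preserves $I$. For small $I$ the reduced planar system has a saddle near the origin, over which $\ph$ rotates with frequency $\nu\omega+\Theta I+O(1/\nu)$. Choose $I=I_Z=O(1/\nu)$ so that this frequency is $\nu\omega$. The planar Hamiltonian is $2\pi$-periodic in $x$, so a level curve $(y_Z(s),x_Z(s))$, with $x_Z(0)=\pi$, joins the saddle to its translate. Integration of the equation for $\ph$ gives a Lagrangian separatrix
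\[
\Gamma(s,\ph)=\big(y_Z(s),\,I_Z,\,x_Z(s),\,\ph+\vartheta(s)\big),\qquad\vartheta(0)=0,
\]
on which the vector field of $Z$ is $L$. The functions $y_Z,x_Z,\vartheta$ are holomorphic in $e^{\pm\lambda_Zs}$ near the two ends, with $\lambda_Z=\lambda+O(1/\nu)$. Local separatrices and finite-time flows depend analytically on the Hamiltonian. Therefore
\begin{equation}\label{close}
\Gamma(s,\ph)=(x_0'(s),0,x_0(s),\ph)+O(1/\nu),
\end{equation}
uniformly on a fixed strip slightly wider than $|\Im s|\leq r$.

\subsection{Splitting problem and the main theorem}

Consider the torus of (\ref{ham}) with frequency $\omega$ near $\{p=0,x=0\}$; its existence and local uniqueness are shown in Section 3. On the upper branch of the separatrix, follow its unstable whisker from $x=0$ and its stable whisker from $x=2\pi$ to the section $x=\pi$. There they are graphs $I=I^{u}(\ph)$ and $I=I^s(\ph)$, and $I^u-I^s=\nabla\fS$ for a function $\fS$ on $\T^n$. The lower branch is treated in the same way. The \emph{splitting distance} is $\fd=\max|\nabla\fS|$.

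Critical points of $\fS$ give the \emph{primary} homoclinic orbits. At such a point let $\fm_1\geq\dots\geq\fm_n$ be the moduli of the eigenvalues of the \emph{splitting matrix} $D^2\fS$. The orbit is transverse in the energy level if and only if $\fm_n>0$.

With $\rho$ given by (\ref{rho}), let $N(k)=\rho|a_k|+\sigma|k|$. Let $E_j=E_j(\eps)$ be the least $E$ such that $\{N\leq E\}$ contains $j$ linearly independent integer vectors.

\begin{theorem}\label{main}
Let $H_0$ and $f$ satisfy the Model statement.

\smallskip\noindent{\rm(a)} For small $\eps$ the whiskered torus with frequency $\omega$ exists. On each branch, and at every primary homoclinic orbit,
\[
\fd\leq e^{-(1-o(1))E_1},\qquad\fm_j\leq e^{-(1-o(1))E_j}\quad(1\leq j\leq n).
\]
{\rm(b)} For almost every $G$, the Hamiltonian $H_0+\eps(f+G)$ has the following properties on each of the two branches.
\begin{enumerate}
\item For all sufficiently small $\eps$ there are at least $2^n$ transverse primary homoclinic orbits.
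\item For all sufficiently small $\eps$ one has $\fd\geq e^{-(K+o(1))E_1}$, and at least two primary homoclinic orbits satisfy
\begin{equation}\label{low}
\fm_j\geq e^{-(K+o(1))E_j}\qquad(1\leq j\leq n).
\end{equation}
\item Every primary homoclinic orbit satisfies (\ref{low}) if $\eps$ avoids a set $\cE$ such that $\operatorname{meas}(\cE\cap(0,\eps))=O(\eps^m)$ for all $m$.
\end{enumerate}
The constant $K$ depends only on $n,\theta,U,\cT,\sigma_0,\sigma$. If $\cT$ is adapted, then $K=1$.
\end{theorem}

The Diophantine condition gives $N(k)\geq c\nu^{1/(\tau+1)}$ for $k\ne0$. The unit ball of $N$ has volume comparable to $1/\nu$, so $c\nu\leq E_1\cdots E_n\leq C\nu$ by Minkowski's second theorem. Hence
\begin{equation}\label{mink}
c\nu^{\frac1{\tau+1}}\leq E_1\leq C\nu^{\frac1n},\qquad E_n\leq C\nu^{1-\frac{n-1}{\tau+1}}=o(\nu).
\end{equation}
In particular, powers of $\nu$ are $e^{o(E_1)}$. Almost every $\omega$ is Diophantine for each $\tau>n-1$, so (\ref{mink}) gives the following.

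\begin{corollary}
For almost every $G$ and all small $\eps$ one has $\fd\geq\exp(-C\eps^{-1/(2n)})$. If $\tau=n-1$, then $\fd$ and all the $\fm_j$ of item 2 lie between $\exp(-C\eps^{-1/(2n)})$ and $\exp(-c\eps^{-1/(2n)})$. For almost every $\omega$ they equal $\exp(-\eps^{-1/(2n)+o(1)})$.
\end{corollary}

\begin{remark}
For $\theta=0$ the bound on $\fd$ in (a) is essentially that of \cite{R}, and (b) shows that the constants $\rho,\sigma$ are optimal. Some genericity is needed, since the whiskers coincide when $f=U(x)$. For $\theta\neq0$ the usual strip is not adapted. Theorem \ref{main} then gives transversality and the order of every exponent, but we do not determine the optimal constant. It is not the one stated in \cite{R}; see Appendix B.
\end{remark}

The reflection $(y,x)\mapsto(-y,-x)$ exchanges the branches. It preserves the hypotheses, the value of $\rho$ and the form of (\ref{gauss}). We therefore consider only the upper branch.

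\section{KAM theory and the splitting potential}

The constructions in this section follow \cite{Sa,R}. We give proofs because we need complex perturbations, and a loss of analyticity of order only $1/\nu$.

\subsection{Hyperbolic KAM theorem}

Use coordinates $w=(u,\ph)$ and conjugate momenta $J=(v,I)$ on $\cV(\varrho,\varsigma)=\{|u|,|v|,|I|<\varrho,\ |\Im\ph|<\varsigma\}$. A holomorphic Hamiltonian $\mathcal K$ is in \emph{Kolmogorov form} if, up to an additive constant,
\[
\mathcal K=\lambda'uv+\nu\omega\cdot I+\tfrac12Q(w)J\cdot J+O(|J|^3),
\]
and $\mathcal K-\nu\omega\cdot I$, $1/\Re\lambda'$ and $\langle Q_{II}(0,\cdot)\rangle^{-1}$ are bounded independently of $\nu$.

\begin{theorem}\label{kam}
Let $\mathcal K$ be in Kolmogorov form on $\cV(\varrho,\varsigma)$. Let $\delta'>0$ be small, and let $P$ be holomorphic with $|P|\leq c\delta'^{\,b}$. There is a canonical map $\Phi_P$ on $\cV(\varrho-\delta',\varsigma-\delta')$ such that $|\Phi_P-\id|\leq C\delta'^{-b}|P|$ and $(\mathcal K+P)\circ\Phi_P$ is in Kolmogorov form. It depends holomorphically on $P$, and is real if $\mathcal K$ and $P$ are.

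If $\mathcal K$ is real, then $\{u=0,J=0\}$ is its only real invariant torus with frequency $\nu\omega$ whose embedding is $c$-close to the trivial one on $|\Im\ph|<\varsigma/2$.
\end{theorem}

\begin{proof}
Write $P=P^0(w)+P^1(w)\cdot J+O(|J|^2)$ and $X=\lambda'u\partial_u+\nu\omega\cdot\partial_\ph$. We seek $\chi=\Sigma(w)+\xi\cdot\ph+Y(w)\cdot J$ and a number $\lambda''$ such that
\[
X\Sigma=P^0-\langle P^0(0,\cdot)\rangle,\qquad
XY-(\lambda'Y_u,0)=P^1-Q\big(\nabla\Sigma+(0,\xi)\big)-(\lambda''u,0).
\]
On a monomial $u^me^{ik\cdot\ph}$ the divisor is $m\lambda'+ia_k$ for $\Sigma$ and $Y_\ph$, and $(m-1)\lambda'+ia_k$ for $Y_u$. The non-zero divisors have modulus at least $c(1+|k|)^{-\tau}$. The obstruction for $Y_\ph$ is removed by the choice of $\xi$, and the one for $Y_u$ by the choice of $\lambda''$. After a loss $\delta'$ of analyticity, all the unknowns are $O(\delta'^{-b}|P|)$. By the equations themselves, so are $\nu\omega\cdot\partial_\ph\Sigma$ and $\nu\omega\cdot\partial_\ph Y$.

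Thus $\mathcal K^+=\mathcal K+\{\mathcal K,\chi\}+P$ is in Kolmogorov form, and differs from $\mathcal K$ by a constant plus $O(\delta'^{-b}|P|)$, uniformly in $\nu$. The time-one map of $\chi$ transforms $\mathcal K+P$ into $\mathcal K^++O(\delta'^{-b}|P|^2)$. Iteration with losses $2^{-j}\delta'$ converges quadratically. Every step is holomorphic in $P$ and preserves reality.

For uniqueness, let $\ph\mapsto(u,\ph+\phi,v,I)$ be an invariant embedding, parameterized so that $\langle\phi\rangle=0$. Let $\epsilon$ be the norm of $(u,\phi,v,I)$ on a strip, and put $L_0=\nu\omega\cdot\partial_\ph$. Hamilton's equations give
\begin{gather*}
L_0I=O(\epsilon^2),\qquad(L_0+\lambda')v=O(\epsilon^2),\qquad(L_0-\lambda')u=O(|J|),\\
L_0\phi=Q_{II}(0,\ph)I+O(|v|+\epsilon^2).
\end{gather*}
After a loss $\delta'$, the first two equations bound $I-\langle I\rangle$ and $v$ by $C\delta'^{-b}\epsilon^2$. The mean of the last one gives such a bound for $\langle I\rangle$, and then it follows for $u$ and $\phi$. Iterating this quadratic inequality shows that all four functions vanish if $\epsilon\leq c$.
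\end{proof}

\subsection{The splitting potential as a function of the perturbation}

Let $N'(k)=r|a_k|+\sigma'|k|$. For functions on $\T^n$ with zero mean put
\[
\|S\|=\sum_{k\neq0}|S_k|\,e^{N'(k)}.
\]
Let $\cD_\nu=\cD(h(r)+C_1/\nu,\ \sigma'+C_1/\nu)$, where $C_1$ is a large constant. Below, $P$ and $g$ are bounded holomorphic periodic functions on $\cD_\nu$.

\begin{proposition}\label{pot}
There is a holomorphic map $P\mapsto S[P]$, defined for $|P|<\nu^{-b}$, with $S[0]=0$ and $\|S[P]\|\leq1$, which has the following properties.
\begin{enumerate}
\item For real $P$ the function $S=S[P]$ is real, and $(Z+P)\circ\Psi^{-1}$ has a whiskered torus with frequency $\nu\omega$. Its primary homoclinic orbits correspond bijectively to the critical points of $S$. Up to factors $(C\nu^b)^{\pm1}$, the distance $\fd$ equals $\max|\nabla S|$, and the $\fm_j$ equal the singular values of $D^2S$.
\item The derivative $\cM$ of the map at $P=0$ is given by
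\begin{equation}\label{mel}
(\cM g)_k=-\int_\R(g\circ\Gamma)_k(s)\,e^{ia_ks}\,ds .
\end{equation}
The integral is taken in the Abel sense, that is with a factor $e^{-\epsilon|s|}$, $\epsilon\downarrow0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Charts.} Near the saddle of the planar system take canonical coordinates $(u,v)$ in which $(e^{\lambda_Zs},0)$ is the point of the separatrix with time $s$. Near the piece $|\Re s|\leq2$ of the complex separatrix take the time $s$ and the energy $\mathsf e$ of the planar system. Complete each chart by the translation of $I$ by $I_Z$ and the cotangent lift of the shift of $\ph$ by $\vartheta$. In both charts $\Gamma$ is the zero section. In the first, $Z$ is in Kolmogorov form, with $Q_{II}=\Theta+O(1/\nu)$. In the second, which we call the middle chart, $Z=\mathrm{const}+\mathsf e+\nu\omega\cdot I+O(|J|^2)$ with $J=(\mathsf e,I)$. There is a chart of the first kind for the stable whisker at $x=2\pi$. All charts have derivatives bounded uniformly in $\nu$.

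\emph{Whiskers.} Let $\Pi_j=\{|\Re s|<1+j/\nu,\ |\Im s|<r+j/\nu,\ |\Im\ph|<\sigma'+j/\nu\}$. Apply Theorem \ref{kam} with a small fixed $\varrho$, with $\varsigma=\sigma'+5/\nu$ and with $\delta'=1/\nu$. Fix a large $T>0$. For $(s,\ph)\in\Pi_4$, take the point of the zero section with coordinates $(e^{\lambda_Z(s-T)},\ph-\nu\omega T)$. Apply to it $\Phi_P$, and then the flow of $Z+P$ for the real time $T$.

For $P=0$ the result is $\Gamma(s,\ph)$. By (\ref{close}), the $1/\nu$-neighbourhoods of these unperturbed trajectories lie in $\cD_\nu$ if $C_1$ is large. The term $\nu\omega\cdot I$ does not contribute to the Lipschitz constant of the vector field. Hence, by Gronwall's inequality, the result for small $P$ differs from $\Gamma(s,\ph)$ by $\lesssim|P|$. So in the middle chart the unstable whisker is the graph of a closed one-form $J^u$ on $\Pi_3$, holomorphic in $P$, with $|J^u|\lesssim|P|$. The stable whisker gives $J^s$ in the same way.

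For real $P$ the two whiskers belong to the same torus, by the uniqueness in Theorem \ref{kam}. So they have the same energy, and $J^u,J^s$ have the same periods. By the identity theorem this holds for complex $P$ too. Thus $J^u-J^s=d\Delta$, with $\Delta(0,0)=0$ and $|\Delta|\lesssim|P|$.

Uniqueness also shows that, for small $\eps$, the torus of (\ref{ham}) does not depend on the auxiliary choices in Lemma \ref{nf} and Section \ref{sep}. The same is then true of the whiskers, which are its strong stable and unstable manifolds.

\emph{Straightening.} Subtracting the two Hamilton--Jacobi equations gives
\[
(L+V\cdot\nabla)\Delta=0,\qquad
V=\int_0^1\partial_J(Z+P)(J^s+t\,d\Delta)\,dt-(1,\nu\omega),
\]
and $|V|\lesssim|P|$ on $\Pi_3$. On $\Pi_0$ use the Banach algebra norm $\|g\|_*=\sum_ke^{\sigma'|k|}\sup_s|g_k(s)|$. A right inverse of $L$ is
\[
(L^{-1}g)_k(s)=\int_{ir\operatorname{sgn}a_k}^se^{ia_k(s'-s)}g_k(s')\,ds' .
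\]
The exponential has modulus at most $1$ on the straight segment of integration, so $L^{-1}$ is bounded uniformly in $\nu$. It preserves reality.

Cauchy's inequalities give $\|\partial^\alpha V/\alpha!\|_*\leq C\nu^{n+|\alpha|}|V|$, and likewise for $\Delta$. By Taylor expansion, $\bb\mapsto L^{-1}[V\circ(\id+\bb)]$ is therefore a contraction of the ball $\|\bb\|_*\leq\nu^{-2}$ when $|P|<\nu^{-b}$. Its fixed point is holomorphic in $P$, vanishes for $P=0$, and satisfies $L[\Delta\circ(\id+\bb)]=0$. Hence
\[
\Delta\circ(\id+\bb)=\mathrm{const}+S(\ph-\nu\omega s),\qquad
\|S\|\leq\|\Delta\circ(\id+\bb)\|_*\lesssim|P| .
\]
This defines $S[P]$.

\emph{Proof of item 1.} The whiskers meet where $d\Delta=0$, that is along the lines $\ph-\nu\omega s=\mathrm{const}$ through the critical points of $S$. Every line $\ph-\nu\omega s=\mathrm{const}$, lifted to the unstable whisker, crosses $x=\pi$ once.

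The whiskers are graphs of bounded slope both in the middle chart and in the scaled variables. The transition map and its inverse have bounded derivatives. In either system the length of the difference of the two one-forms is comparable to the distance from a point of one whisker to the other whisker. At an intersection point, the Hessians of the difference in the two systems are related by left and right factors which are bounded together with their inverses. In either system the difference of the generating functions is constant along a vector field of size $O(\nu)$, whose $s$- or $x$-component is bounded away from zero. So restriction to a section costs at most a power of $\nu$. So does undoing the scaling.

\emph{Proof of item 2.} The first variation of the unstable whisker in the direction $g$ is a closed one-form $d\Sigma^u+\xi^u\cdot d\ph$ on the half-cylinder $s\leq1$ of $\Gamma$. Here $\Sigma^u$ is holomorphic in $e^{\lambda_Zs}$ near $s=-\infty$. The energy is constant on the whisker, so $L\Sigma^u+g\circ\Gamma$ is constant. For $k\neq0$ this equation has only one solution with a limit at $-\infty$, namely the Abel integral
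\[
\Sigma^u_k(s)=-\int_{-\infty}^se^{ia_k(s'-s)}(g\circ\Gamma)_k(s')\,ds'.
\]
For $\Sigma^s_k$ the lower limit is $+\infty$. Since $\Delta$ and $\bb$ vanish at $P=0$, subtraction gives (\ref{mel}).
\end{proof}

\section{Lower bounds and transversality}

\subsection{Preliminaries}\label{prel}

Let $E_j'$ be the successive minima of $N'$, attained at independent vectors $k_1,\dots,k_n\in\Z^n$. Then
\begin{equation}\label{EE}
\min(r/\rho,\,\sigma'/\sigma)\,E_j\leq E'_j\leq E_j .
\end{equation}
Use the local coordinates $\psi_j=k_j\cdot\ph$ on $\T^n$, and write $\partial_j=\partial/\partial\psi_j$. The integer matrix $(k_j)$ has entries $O(\nu)$. So its norm, the norm of its inverse and the $\psi$-volume of $\T^n$ are all $\lesssim1$.

An integer vector with $N'(k)<E'_j$ lies in the span of $k_1,\dots,k_{j-1}$, and then $\partial_je^{ik\cdot\ph}=0$. It follows that on $\T^n$
\begin{equation}\label{der}
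|\partial_j\partial^\alpha S|\lesssim e^{-E'_j}\|S\|,\qquad|\alpha|\leq4 .
\end{equation}
If $S$ has only harmonics with $N'(k)>2E'_d$, the factor $e^{-E'_j}$ can be replaced by $e^{-2E'_d}$.

\subsection{Test perturbations}

For a function $g(q)$ with Fourier coefficients $\hat g_{m,k}$, $k\neq0$, in the original angles, put $\|g\|_\cH^2=\sum|\hat g_{m,k}|^2/w_{m,k}^2$. This is the Cameron--Martin norm of the series (\ref{gauss}).

\begin{lemma}\label{test}
There is $\eta>0$ with the following property. For each $d\leq n$ there are entire periodic functions $g^1(q),\dots,g^d(q)$, containing only harmonics with $|k|>(\log\nu)^2$, such that
\begin{gather*}
|g^j\circ\Psi|\leq C\nu\ \text{ on }\cD_\nu,\qquad\|g^j\|_\cH\leq C\nu e^{2\eta E'_d},\\
\cM(g^j\circ\Psi)=e^{-E'_j}e^{i\psi_j}+R^j .
\end{gather*}
Here $\|R^j\|\leq1$, and $R^j$ has only harmonics with $N'(k)>2E'_d$. The number $\eta$ depends only on $r,\sigma',\theta,U$ and the domains. If $\cT$ is adapted, it can be made arbitrarily small by taking $(r,\sigma')$ close to $(\rho,\sigma)$.
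\end{lemma}

\begin{proof}
Let $\mathcal I=\{k\neq0:N'(k)\leq2E'_d\}$. By (\ref{mink}) and the Diophantine condition, $|k|\geq c\nu^{c}>(\log\nu)^2$ on $\mathcal I$. Fix an integer $l$ with $2l\geq n+\tau+2$. For $k\in\mathcal I$ take the function $W$ of Proposition \ref{peak} with $a=a_k$ and $\varsigma=k\cdot\theta$. In the scaled variables put
\[
g^{(k)}=-e^{-\sigma'|k|}(1-\cos x)^le^{W(x)}e^{ik\cdot\ph}.
\]
This function is periodic. Since $|a_k|+|k|=o(\nu)$, the bounds (\ref{A3}) give $|g^{(k)}\circ\Psi|\leq C\nu^{1/2}$ on $\cD_\nu$.

Choose $\cT(\sigma_0^+,\sigma^+)$ containing the closure of $\cT$. The norm $\|g\|_\cH$ is at most $C$ times the supremum of $|g|$ on this larger tube. So (\ref{A3}) gives
\[
\|g^{(k)}\|_\cH\leq C\nu^{1/2}e^{\eta N'(k)},\qquad
\eta=\max\Big\{C_0\frac{\sigma_0^+-h(r)}r,\ \frac{\sigma^+-\sigma'}{\sigma'}\Big\}.
\]
In the adapted case $(\sigma_0^+,\sigma^+)$ can be taken arbitrarily close to $(\sigma_0,\sigma)$. As $h(r)\to\sigma_0$ and $C_0$ does not depend on $r$, the number $\eta$ can be made arbitrarily small.

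We claim that
\begin{equation}\label{col}
\big\|\cM(g^{(k)}\circ\Psi)-e^{-N'(k)}e^{ik\cdot\ph}\big\|\leq CE'_n/\nu .
\end{equation}
Put $\mathcal F=g^{(k)}\circ\Psi\circ\Gamma$ and $\mathcal F^0=g^{(k)}(x_0(s),\ph)$. By (\ref{A1}), formula (\ref{mel}) with $\mathcal F^0$ in place of $\mathcal F$ gives exactly $e^{-N'(k)}e^{ik\cdot\ph}$. To estimate the contribution of $\mathcal F-\mathcal F^0$ to a harmonic $k'$, move the contour to $\Im s=r\operatorname{sgn}a_{k'}$. This produces the factor $e^{-r|a_{k'}|}$. Split the contour at $|\Re s|=T_\nu=\lambda^{-1}\log\nu$.

On the central part use the algebra norm $\|g\|_{\sigma'}=\sum_{k'}|g_{k'}|e^{\sigma'|k'|}$. By Lemma \ref{nf} and (\ref{close}), the $q$-component of $\Psi\circ\Gamma$ differs from $(x_0(s),\ph)$ by $O(1/\nu)$ on $|\Im\ph|<\sigma'+\delta/2$, and hence in this norm. The derivatives of $W(x)+ik\cdot\ph$ are $O(E'_n)$. The distance from $x_0(s)$ to $2\pi\Z$ is $O(e^{-\lambda|\Re s|})$, and $1/\nu\leq e^{-\lambda|\Re s|}$. Taylor expansion now gives
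\[
\|(\mathcal F-\mathcal F^0)(s,\cdot)\|_{\sigma'}\leq C(E'_n/\nu)\,|e^{W(x_0(s))}|\,e^{-\lambda|\Re s|}.
\]
By (\ref{A2}), the central part contributes at most $CE'_n/\nu$ to (\ref{col}).

On the left tail $u=e^{\lambda_Zs}$ satisfies $|u|\leq2/\nu$. For $|u|\leq4/\nu$ and $|\Im\ph|\leq\sigma'+1/\nu$, the function $\mathcal F$ is holomorphic in $(u,\ph)$ and bounded by $C\nu^{1/2-2l}$. Integrate its Taylor series in $u$ term by term. The divisors $m\lambda_Z+ia_{k'}$ have modulus at least $c|k'|^{-\tau}$. After summation over $k'$, the contribution is at most $C\nu^{n+\tau+1/2-2l}\leq C/\nu$. The same holds for $\mathcal F^0$ and for the right tail. This proves (\ref{col}).

Consider the operator on $\ell^1(\mathcal I)$ with the matrix $e^{N'(k')}\cM(g^{(k)}\circ\Psi)_{k'}$. By (\ref{col}) and (\ref{mink}), it differs from the identity by at most $1/2$ in norm. Let $(c^j_k)$ be the preimage of the basis vector with index $k_j$. Then $\sum_k|c^j_k|\leq2$, and $g^j=\sum_kc^j_kg^{(k)}$ has the required properties.
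\end{proof}

\subsection{Critical points in a random family}\label{crit}

We apply Lemma \ref{nf} to $f+G$ on the event $|f+G|\leq B$. Fix $\nu$ and $d\leq n$, and condition on $G^\lo$. This fixes $\Psi$, $Z$ and the $g^j$. For a holomorphic $g$, let $\Re g$ denote the holomorphic extension of its real part from real points. Orthogonal projection in $\cH$ gives
\[
G^\hi=G^\perp+\sum_{j\leq d}\Re(\xi_jg^j),
\]
where $\xi\in\C^d$ is Gaussian and independent of $G^\perp$. The $2d$ functions $\Re g^j$, $\Re(ig^j)$ are linearly independent by Lemma \ref{test}, and their Gram matrix is the inverse covariance matrix of $\xi$. By Hadamard's inequality,
\begin{equation}\label{dens}
\text{the density of }\xi\text{ is }\lesssim e^{4n\eta E'_d}.
\end{equation}

Condition also on $G^\perp$, and let $\cC=\{\xi:|f+G|\leq B\}$. For $\xi\in\cC$ and $0\leq t\leq\nu^{-M}$, let $S(t,\xi)=S[P]$ with $P$ given by (\ref{P}). Cauchy's inequalities for the map of Proposition \ref{pot} give $\|S(t,\xi)-S(t',\xi)\|\lesssim|t-t'|$ and
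\begin{equation}\label{lip}
\Big\|S(t,\xi)-S(t,\xi')-\sum_j\Re\big((\xi_j-\xi'_j)\,\cM(g^j\circ\Psi)\big)\Big\|\lesssim\nu^{-M}|\xi-\xi'| .
\end{equation}

Define the normalized gradient and Hessian in the first $d$ variables by
\[
F=\big(e^{E'_j}\partial_jS\big)_{j\leq d},\qquad
A=\big(e^{(E'_i+E'_j)/2}\partial_i\partial_jS\big)_{i,j\leq d},
\]
and put $D=\operatorname{diag}(e^{-E'_j})_{j\leq d}$. Write $\psi=(\psi',\psi'')$ with $\psi'\in\R^d$, and let $F',F''$ be the derivatives of $F$ in $\psi'$. The matrix $F'=D^{-1/2}AD^{1/2}$ has the same eigenvalues as the symmetric matrix $A$. By (\ref{der}), the functions $F$ and $A$, their $\psi$-derivatives up to order three, and their Lipschitz constants in $t$ are $\lesssim1$.

For fixed $(t,\psi)$ introduce real coordinates $(\alpha,\beta)$ on $\C^d$ by $\xi_je^{i\psi_j}=-\beta_j-i\alpha_j$. The powers of $\nu$ hidden in (\ref{der}) and (\ref{lip}) do not depend on $M$. We fix $M$ so large that these estimates and Lemma \ref{test} give, uniformly as $\nu\to\infty$,
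\begin{equation}\label{lin}
\begin{aligned}
F(\xi)-F(\xi')&=\alpha-\alpha'+o(1)|\xi-\xi'|,\\
A(\xi)-A(\xi')&=\operatorname{diag}(\beta-\beta')+o(1)|\xi-\xi'| .
\end{aligned}
\end{equation}
Since $\|S\|\leq1$, the harmonics $k_j$ in (\ref{lip}) also show that $\cC$ has bounded diameter.

\begin{lemma}\label{wm}
Fix $(t,\psi)$, an integer $m$ with $1\leq m\leq d$, and $0<z_1\leq z_2$. The set of $\xi\in\cC$ for which $|F|\leq z_1$ and $A$ has at least $m$ eigenvalues in $[-z_2,z_2]$ has measure at most $Cz_1^dz_2^m$.
\end{lemma}

\begin{proof}
For each such $\xi$ there is a $d\times m$ matrix $V$ with orthonormal columns and $\|AV\|\leq z_2$. Divide the set into boundedly many parts, so that in each part $V$ can be chosen within a small constant $c_1$ of a fixed matrix $V_0$ of this kind. By the Cauchy--Binet formula, some set $\mathcal J$ of $m$ rows of $V_0$ has determinant at least $c$ in modulus.

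Let $\xi,\xi'$ belong to the same part, with matrices $V,V'$, and suppose that $\beta-\beta'$ is supported on $\mathcal J$. Then $\|V_0^T\operatorname{diag}(\beta-\beta')V_0\|\geq c|\beta-\beta'|$. Since $A$ is symmetric, $\|V^T(A(\xi)-A(\xi'))V'\|\leq2z_2$. For small $c_1$, these facts and (\ref{lin}) give $|\xi-\xi'|\leq Cz_2$. Hence the projection of the part to the $\beta$-space has measure at most $Cz_2^m$. For fixed $\beta$, the first line of (\ref{lin}) confines $\alpha$ to a set of diameter $Cz_1$.
\end{proof}

Put
\[
z=e^{-5n\eta E'_d},\qquad\zeta=z^{n^2+n},\qquad\Lambda=15n^2(n+1)\eta,
\]
so that $\zeta^3=e^{-\Lambda E'_d}$. Note that $z$ is smaller than any power of $1/\nu$. Call $d$ \emph{admissible} if $d=n$ or $E'_{d+1}\geq(1+\Lambda)E'_d$. In that case (\ref{der}) shows that the derivatives of $F$ and $A$ in $\psi''$ are $\lesssim\zeta^3$.

As $t$ varies, critical points of $S$ may collide. The next lemma says that, for most $\xi$, they do so only in folds.

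\begin{lemma}\label{fold}
Let $d$ be admissible.
\begin{enumerate}
\item The pairs $(t,\xi)$ for which $A$ has an eigenvalue in $[-z,z]$ at some zero of $F$ form a set of measure $\lesssim z$.
\item Outside a set of $\xi\in\cC$ of measure $\lesssim z$, the following holds for all $t$ and at all zeros of $F$. If $F'v=\mu v$ with $|v|=1$ and $|\mu|\leq\zeta^2$, then $\mu$ is a simple eigenvalue and $|\partial_v^3S|>\zeta|Dv|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we integrate the bound of Lemma \ref{wm} over $(t,\psi)$ and use Fubini's theorem.

1. Move $\psi'$ by at most $z$ and $\psi''$ by at most $1$ from a zero of the stated kind. Then $|F|$ and one eigenvalue remain $\lesssim z$, on a set of $\psi$ of measure at least $cz^d$. So the measure of the pairs is $\lesssim z^{d+1}/z^d$.

2. Let $\Xi$ be the set of $\xi$ for which, at some $(t,\psi)$, one has $F=0$ and $A$ has two eigenvalues in $[-z,z]$. Moving $t$ by at most $z$ as well, and taking $m=2$, we get $\operatorname{meas}\Xi\lesssim z^{d+2}/z^{d+1}=z$.

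Suppose that $\xi\notin\Xi$ and the assertion fails at $(t_0,\psi_0)$. The eigenvalues other than $\mu$ exceed $z$ in modulus, so $\mu$ is simple and $|\partial_v^3S|\leq\zeta|Dv|$. Since $DF'$ is symmetric, the unit vector $w=Dv/|Dv|$ satisfies $w^TF'=\mu w^T$. Moreover
\[
|w\cdot F''(v,v)|=|\partial^3_vS|/|Dv|\leq\zeta .
\]
The matrix $F'-\mu$ has range $w^\perp$. The trace of its adjugate is the product of its non-zero eigenvalues, which has modulus at least $(z/2)^{d-1}$. So its non-zero singular values are $\gtrsim z^{d-1}$. Hence there is $u\in\R^d$ with
\[
|u|\lesssim z^{1-d},\qquad|F'u+F''(v,v)|\leq\zeta+|\mu||u|\leq2\zeta .
\]

Consider the arc $c(s)=\psi'_0+sv+s^2u/2$, $|s|\leq\zeta$, on which $c'=v+o(1)$. At $s=0$ the function $F\circ c$ vanishes, and its first two derivatives are at most $\zeta^2$ and $2\zeta$. Its third derivative is $\lesssim z^{1-d}$ on the arc. So along the arc
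\[
|F|\lesssim\zeta^3z^{1-d},\qquad|\det A|=|\det F'|\lesssim|F'c'|\lesssim\zeta^2z^{1-d}.
\]
The matrix $A$ varies by $\lesssim\zeta$ along the arc, so $d-1$ of its eigenvalues stay above $z/2$ in modulus. The remaining one is therefore $\lesssim\zeta^2z^{2-2d}$.

This bound and the bound on $|F|$ persist when $|t-t_0|\leq\zeta^3$, the point $\psi'$ is within $\zeta^3$ of the arc, and $|\psi''-\psi_0''|\leq1$. These $(t,\psi)$ form a set of measure at least $c\zeta^{3d+1}$. By Lemma \ref{wm} with $m=1$, the measure of the set of such $\xi$ is
\[
\lesssim\frac{(\zeta^3z^{1-d})^d\,\zeta^2z^{2-2d}}{\zeta^{3d+1}}=\zeta z^{-(d-1)(d+2)}\leq z^2 .
\]
\end{proof}

\begin{lemma}\label{ext}
Let $d$ be admissible, and let $\xi$ lie outside the exceptional set in item 2 of Lemma \ref{fold}. Then for every $t$ one has $|\det A|\geq\zeta^{3n}$ at each global maximum and minimum of $S$. If $d=n$, then $S$ has at least $2^n$ non-degenerate critical points.
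\end{lemma}

\begin{proof}
At a global extremum let $F'v=\mu v$ with $|v|=1$ and $|\mu|\leq\zeta^3$. There $|\partial_v^2S|=|\mu\,v\cdot Dv|\leq\zeta^3|Dv|$. By (\ref{der}), $|\partial_v^4S|\lesssim\sum_j|v_j|e^{-E'_j}\lesssim|Dv|$ everywhere. The increments of $S$ at the two points $\psi\pm sv$ cannot have opposite signs, so Taylor's formula gives
\[
|\partial_v^3S|\,s^3\lesssim(\zeta^3s^2+s^4)\,|Dv|\qquad(s>0).
\]
With $s=\zeta^{3/2}$ we get $|\partial_v^3S|\lesssim\zeta^{3/2}|Dv|$, which contradicts Lemma \ref{fold}. So all eigenvalues of $A$ exceed $\zeta^3$ in modulus.

Let $d=n$. At a degenerate critical point the Hessian has a one-dimensional kernel, on which the cubic form does not vanish. By the Morse lemma with parameters, $S=\mathrm{const}+x_1^3\pm x_2^2\pm\dots\pm x_n^2$ in suitable local coordinates. Such a point is isolated. Adding a small positive multiple of $x_1$, multiplied by a cut-off function, removes it and creates no other critical point. We thus obtain a Morse function on $\T^n$ whose critical points are the non-degenerate critical points of $S$. By the Morse inequalities there are at least $2^n$ of them.
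\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}

(a) Apply Lemma \ref{nf} and Proposition \ref{pot}. By (\ref{der}), $\fd\lesssim e^{-E'_1}$, and rows $j,\dots,n$ of the matrix $(\partial_i\partial_{i'}S)$ are $\lesssim e^{-E'_j}$. Hence $\fm_j\lesssim e^{-E'_j}$. Now use (\ref{mink}) and (\ref{EE}), and let $(r,\sigma')\to(\rho,\sigma)$.

(b) Fix $B$, $r$ and $\sigma'$. Cover a punctured right neighbourhood of $0$ by consecutive intervals $[\eps,\eps(1+\nu^{-M})]$. Only polynomially many of them, as a function of $m$, have $\nu\in[m,m+1]$.

For one interval consider the event that $|f+G|\leq B$ and the assertion in item 2 of Lemma \ref{fold} fails for some admissible $d$. This event is defined in terms of $S$ alone, without the test perturbations. It is measurable, because the constructions leading to $S$ are continuous in the perturbation. By (\ref{dens}) and Lemma \ref{fold}, its probability is
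\[
\lesssim\sum_de^{-n\eta E'_d}\leq n\exp(-c\nu^{1/(\tau+1)}).
\]
These bounds are summable over the intervals. Apply the Borel--Cantelli lemma for each integer $B$. It follows that, almost surely, the conclusions of Lemma \ref{ext} hold for all small $\eps$ and all admissible $d$. The case $d=n$ gives item 1.

Given $j$, let $d\geq j$ be the least admissible index, so that $E'_d\leq(1+\Lambda)^{n-1}E'_j$. Consider a critical point with $|\det A|\geq\zeta^{3n}$. The block $(\partial_i\partial_{i'}S)_{i,i'\leq d}$ has determinant at least $\zeta^{3n}e^{-E'_1-\dots-E'_d}$ in modulus. As in (a), its $i$th singular value is $\lesssim e^{-E'_i}$ for each $i$. So the $j$th one is $\gtrsim\zeta^{3n}e^{-E'_j}$. The singular values of a matrix are at least those of a block. Therefore
\begin{equation}\label{fin}
\fm_j\gtrsim e^{-K'E_j},\qquad K'=1+n\Lambda(1+\Lambda)^{n-1}.
\end{equation}
By Lemma \ref{ext} this holds for all $j$ at a maximum and at a minimum of $S$, which are different points. Splitting the Fourier series of $S$ at $N'(k)=\nu$ gives $\fm_1\lesssim\max_k|S_k|+e^{-\nu/2}\lesssim\fd+e^{-\nu/2}$. Since $E_1=o(\nu)$, we get $\fd\gtrsim e^{-K'E_1}$. This proves item 2 with $K=K'$.

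Let $\cE$ be the set of values $\eps(1+t)$ which are exceptional in the sense of item 1 of Lemma \ref{fold}, for some admissible $d$. Outside $\cE$ we have $|\det A|\geq z^d\geq\zeta^{3n}$ at every critical point, and (\ref{fin}) follows. On the event $|f+G|\leq B$, the expected measure of the part of $\cE$ in one interval is $\lesssim\exp(-c\nu^{1/(\tau+1)})$. These bounds remain summable after multiplication by any power of $\nu$. This proves item 3 with $K=K'$.

If $\cT$ is adapted, take a sequence of pairs $(r,\sigma')$ along which $\eta\to0$, and so $K'\to1$. Almost surely the above holds for all of them, which gives item 2 with $K=1$. For item 3, let $\cE_i$ be the corresponding exceptional sets. Choose $\eps_i\downarrow0$ so that, for $\eps\leq\eps_i$, the $i$th estimate (\ref{fin}) holds in the form $\fm_j\geq e^{-(K'+1/i)E_j}$ outside $\cE_i$, and $\operatorname{meas}(\cE_i\cap(0,\eps))\leq2^{-i}\eps^i$. Then take $\cE=\bigcup_i\cE_i\cap(\eps_{i+1},\eps_i]$. $\Box$

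\appendix
\section{Peak functions on the complex separatrix}

\begin{proposition}\label{peak}
Fix an integer $l\geq1$, $r\in(\rho/2,\rho)$ and $\bar\sigma>\sigma_0$. For all real $a$ and $\varsigma$ there is an entire function $W$ with $e^{W(x+2\pi)}=e^{2\pi i\varsigma}e^{W(x)}$ such that
\begin{gather}
\int_\R(1-\cos x_0(s))^le^{W(x_0(s))}e^{ias}\,ds=e^{-r|a|},\label{A1}\\
\int_{\Im s=\pm r}|e^{W(x_0(s))}|\,e^{-\lambda|\Re s|}\,|ds|\leq C,\label{A2}\\
\begin{aligned}
|e^{W(x)}|&\leq C(1+|a|)^{1/2}&&\text{for }|\Im x|\leq h(r),\\
|W'(x)|&\leq C+C_0|a|&&\text{for }|\Im x|\leq\bar\sigma .
\end{aligned}\label{A3}
\end{gather}
The constants do not depend on $a$ or $\varsigma$, and $C_0$ depends only on $U,\sigma_0,\bar\sigma$.
\end{proposition}

\begin{proof}
By complex conjugation we may assume that $a\geq0$. First let $a$ be large.

Suppose that $|\Im s|=r$ and $|\Im x_0(s)|=h(r)$. The tangential derivative of $\Im x_0$ vanishes there, so $x_0'(s)$ is real. By (\ref{mp}), $x_0'(s)$ has the sign of $\Im s\cdot\Im x_0(s)$, and $x'_0(0)\leq|x_0'(s)|\leq\bar y$. Choose such a point $s_*$ with $\Im s_*=r$, and put $x_*=x_0(s_*)$, $y_*=x_0'(s_*)$.

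Each of the lines $\Im s=\pm r$ contains at most one point where $x_0\equiv x_*$ modulo $2\pi$. Indeed, at two such points $x_0'$ would have the same sign and the same square $-2U(x_*)$. Then $x_0$ modulo $2\pi$ would have a real period, which it does not.

Choose $m\in-\varsigma+\Z$ with $|m-a/y_*|\leq1$. Let $c_2=(2\bar y\sinh2\sigma_0)^{-1}$ and
\[
W_0(x)=-im(x-x_*)+c_2a\,(\cos(x-x_*)-1).
\]
This function has the required periodicity and satisfies the bound on the derivative in (\ref{A3}). Write $x-x_*=u+iv$. For $|\Im x|\leq h(r)$ we have $vy_*\leq0$ and $|v|\leq2\sigma_0$. Since $\cos u\cosh v-1\leq(\cos u-1)+|v|\sinh2\sigma_0$, it follows that
\begin{equation}\label{pk}
\Re W_0(x)\leq C-a\Big(\frac{|v|}{2\bar y}+c_2(1-\cos u)\Big).
\end{equation}
On the lines $\Im s=\pm r$ the bracket vanishes only at the points found above. It is at least quadratic near them, and bounded below away from them, including at the two ends. So the integrals (\ref{A2}) for $W_0$ are $O(a^{-1/2})$.

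Move the integral (\ref{A1}) for $W_0$ to the line $\Im s=r$. The integrand is $e^{ias_*}e^{a\Phi(s)}$ times the amplitude $(1-\cos x_0)^le^{-i(m-a/y_*)(x_0-x_*)}$, where
\[
\Phi(s)=i(s-s_*)-i(x_0(s)-x_*)/y_*+c_2\big(\cos(x_0(s)-x_*)-1\big).
\]
We have $\Phi(s_*)=\Phi'(s_*)=0$, and $-\Re\Phi$ is at least the bracket in (\ref{pk}). The amplitude is uniformly integrable, and its value $(1-\cos x_*)^l$ at $s_*$ is not zero because $\Im x_*\neq0$. By Laplace's method, the modulus of the integral lies between $ca^{-1/2}e^{-ra}$ and $Ca^{-1/2}e^{-ra}$ for $a\geq a_0$. Add to $W_0$ the constant which makes (\ref{A1}) hold. Then (\ref{A2}) and (\ref{A3}) follow.

For $0\leq a\leq a_0$ reduce $\varsigma$ to $[0,1)$ and take $W_0=i\varsigma x-T(1+\cos x)$. As $T\to\infty$, the integral over $\R$ concentrates at $s=0$. Its modulus is asymptotic to a positive multiple of $T^{-1/2}$, uniformly in $a$ and $\varsigma$. Fix a large $T$ and normalize as before.
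\end{proof}

\section{The usual strip when $\theta\neq0$}

For perturbations bounded on $|\Im q|<\sigma$, which may depend on $\eps$, the bound stated in \cite[Theorem 1]{R} has the form
\begin{equation}\label{old}
C\sum_{k'\neq0}\exp\big(-|k'\cdot(c\nu\omega+\sigma_2\theta)|-\sigma_1|k'|\big).
\end{equation}
Here $c,\sigma_2>0$, and $\sigma_1<\sigma$ is arbitrary. The following example shows that such a bound cannot hold with fixed $c,\sigma_2$ and $\sigma_1$ close to $\sigma$.

Take $n=2$, $\theta=(1/2,0)$, $\Theta=\id$ and $H_0$ quadratic. Let $\omega=(\alpha,1)$ with the Diophantine number $\alpha=\sum_{m\geq1}3^{-6^m}$. For large $m$ put $\ell=3^{6^m}$ and $\nu=\ell^3$. Let $k=(\ell,-\ell\alpha_m)$, where $\alpha_m$ is the $m$th partial sum. Then $a=a_k\sim\ell^{-2}$, and $\varsigma=k\cdot\theta=\ell/2$ satisfies $e^{2\pi i\varsigma}=-1$. In the original angles take
\[
f=\cos x-1+P,\qquad P=e^{-\sigma|k|}\cos(k\cdot\ph).
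\]

The proof of Proposition \ref{pot} applies with $Z=Z_0$, $\Psi=\id$ and any small $r,\sigma'>0$. Choose them so that $|P|\leq Ce^{-0.9\sigma|k|}$ on $\cD_\nu$. Then $\|S[P]-\cM P\|\lesssim e^{-1.8\sigma|k|}$. Integration by parts in (\ref{mel}) gives
\[
(\cM P)_k=e^{-\sigma|k|}\frac{\varsigma}{2a}\int_\R x_0'\,e^{i\varsigma x_0}e^{ias}\,ds
=e^{-\sigma|k|}\frac{\varsigma}{2a}\Big(\frac{2i}\varsigma+O(a)\Big).
\]
Since $a\varsigma\to0$, the splitting is $\gtrsim e^{-\sigma|k|}$.

In (\ref{old}) the terms $k'=\pm k$ are $O(e^{-\sigma_1|k|-\sigma_2\ell/2})$. The terms with $|k'|\geq2|k|$ sum to $\lesssim e^{-2\sigma_1|k|}$. The remaining $k'$ are not proportional to the primitive vector $k$. They satisfy $|k'\cdot\omega|\geq1/(2\ell)$, so their terms sum to $\lesssim e^{-c\ell^2/4}$. For $\sigma_1$ close to $\sigma$, the sum (\ref{old}) is therefore exponentially smaller than the splitting.

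\end{document}
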